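\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\HH}{\mathbb{H}}\newcommand{\D}{\mathbb{D}}
\newcommand{\Ocal}{\mathcal{O}}\newcommand{\Fcal}{\mathcal{F}}\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ccal}{\mathcal{C}}\newcommand{\Qcal}{\mathcal{Q}}\newcommand{\ef}{\mathfrak{e}}
\newcommand{\qbf}{\mathbf{q}}\newcommand{\dxdy}{\frac{dxdy}{y^2}}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mp}{Mp}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\side}{side}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[thm]
\newtheorem{lem}[thm]{Lemma}
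\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Periods of regularized theta lifts over closed flats}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of the Gross--Zagier algebraicity conjecture for orthogonal groups of arbitrary signature $(p,q)$, with closed maximal flats in the role of CM points. Over every such flat, the periods of the Bruinier--Funke lift of a weakly holomorphic form, and of its higher versions, are linear forms in logarithms of algebraic numbers. We determine the prime factorization of these numbers. For two closed geodesics on the modular curve, this gives a real quadratic version of the conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

The regularized lift of Borcherds \cite{Bor98} sends a weakly holomorphic modular form to the logarithm of the norm of a meromorphic form on a Shimura variety of signature $(p,2)$. Applying raising operators to the input gives the higher Green functions. Gross--Zagier \cite{GZ86} and Gross--Kohnen--Zagier \cite{GKZ87} predicted that their values at individual CM points are still logarithms of algebraic numbers, up to an algebraic factor. After work of several authors, among them \cite{Via11,BEY21}, this was proved for products of modular curves by Li \cite{Li23} and Bruinier--Li--Yang \cite{BLY25}.

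Bruinier and Funke \cite{BF04} defined a regularized lift in every signature $(p,q)$. It is a singular $(q-1)$-form. In general the underlying space is not algebraic, and much less is known about special values. In Lorentzian signature there are the results of \cite{BS21,HIPS24}, and the rational cycle integrals of \cite{LS22}. In higher rank, Branchereau \cite{Bra25} works on the subspace $\GL_N(\R)^+/\SO(N)$ in signature $(N,N)$. He multiplies the kernel by an invariant $1$-form and integrates over the torus of a totally real field. After averaging against a quadratic character, logarithms of algebraic numbers appear. His proof uses the explicit Fourier expansion of the derivative of a Hilbert--Eisenstein series.

In this paper, we prove algebraicity in every signature, for every closed maximal flat and for all higher lifts, without averaging. The theta series attached to a closed flat come from cusp forms of weight one, so there is no Eisenstein family to differentiate. We replace it by a vanishing theorem for the homology of quaternionic Shimura varieties.

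\subsection{The higher lifts}
Let $(V,Q)$ be a rational quadratic space of signature $(p,q)$ with $p\geq q\geq 1$, and put $k=\frac{p+q}{2}$. Let $\Lambda\subset V$ be an even lattice with dual $\Lambda^\vee$ and Weil representation $\rho_\Lambda$. Let $\D$ be the space of negative $q$-planes in $V_\R$. The kernel of Bruinier--Funke is a $(q-1)$-form $\Theta_\psi(z,\tau)$ on $\D$, of weight $k-2$ in $\tau=x+iy$.

Let $j\geq 0$, and let $f$ be a weakly holomorphic form of weight $2-k-2j$ for $\bar\rho_\Lambda$, with components
\[
f_v(\tau)=\sum_{n\gg-\infty}c_f(v,n)e(n\tau),\qquad v\in\Lambda^\vee/\Lambda,\quad e(x)=e^{2\pi ix}.
\]
We write $\partial=\frac{1}{2\pi i}\frac{\partial}{\partial\tau}$, and $\delta=\partial-\frac{w}{4\pi y}$ for the raising operator in weight $w$. The higher lift of $f$ is
\begin{equation}\label{lift}
\Phi^j(z,f)=\lim_{Y\to\infty}\int_{\Fcal_Y}\big\langle(-\delta)^jf(\tau),\Theta_\psi(z,\tau)\big\rangle\dxdy ,
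\end{equation}
where the pairing is bilinear and $\Fcal_Y$ is the standard fundamental domain of $\SL_2(\Z)$ cut off at height $Y$. For $j=0$ this is the lift of \cite{BF04}, up to normalization.

\subsection{Periods over flats}
A maximal flat $A\subset\D$ corresponds to an orthogonal decomposition of $V_\R$ into $q$ hyperbolic planes $H_1,\dots,H_q$ and a positive definite space $H_0$. Choose coordinates $a_l,b_l$ on $H_l$ in which the quadratic form is $Q_l=a_lb_l$. They give linear coordinates $t_1,\dots,t_q$ on $A\simeq\R^q$. We call $A$ \emph{closed} if its stabilizer in $\mathrm{O}(\Lambda)$ acts cocompactly on it. In that case (Lemma \ref{structure}) there is an orthogonal decomposition
\begin{equation}\label{decomp}
V=K_1\oplus\dots\oplus K_r\oplus V_+ .
\end{equation}
Here $V_+$ is positive definite, and $K_a$ is a quadratic extension of a totally real field $F_a$, with a quadratic form $\tr_{F_a/\Q}(\lambda_av\bar v)$. The planes $H_l$ correspond to the real places of the $F_a$ that split in $K_a$. A group of units $U\simeq\Z^q$ acts on $A$ by translations, and the \emph{periods} of the lift over the torus $T=U\backslash A$ are
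\[
I_\mu(f)=\int_Tdt_\mu\wedge\Phi^j(z,f),\qquad 1\leq\mu\leq q .
\]

Let $K/F$ be any one of the extensions in \eqref{decomp}, with scalar $\lambda$. Number the planes so that $H_1,\dots,H_s$ are those in $K\otimes\R$, and let $\sigma_\mu\colon K\to\R$ be the embedding through which $K$ acts on $a_\mu$. Let $K^1$ be the group of elements of relative norm one, and $\Ocal_K^1$ its subgroup of units. For $\mu\leq s$ we set
\[
\reg_\mu\colon F\otimes_\Z K^1\longrightarrow\R,\qquad c\otimes\alpha\longmapsto\sigma_\mu(c)\log|\sigma_\mu(\alpha)| .
\]
For $v\in V$, let $v_K$ be its component in $K$ and put $\nu(v)=\lambda v_K\bar v_K\in F$. We call $v$ \emph{positive} if $Q_l(v)>0$ for $l=1,\dots,q$. This means that the special cycle of $v$ meets $A$ in a single point, and the sign of the intersection is $\sgn(v)=\prod_l\sgn a_l(v)$. Finally, let
\[
P_j(X,Y)=\sum_{n=0}^j(-1)^n\binom jn\binom{k+j-2}{n}X^nY^{j-n}.
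\]

\begin{thm}\label{main}
Let $A$ be a closed maximal flat, and suppose that $f$ has rational Fourier coefficients. There is an element $\kappa(f)\in F\otimes K^1$ such that
\[
I_\mu(f)=\reg_\mu\big(\kappa(f)\big)\qquad\text{for all }\mu=1,\dots,s .
\]
Modulo $F\otimes\Ocal_K^1$ it is given by the finite sum
\begin{equation}\label{factor}
\kappa(f)\equiv\frac12\sum_{\substack{v\in U\backslash\Lambda^\vee\\ v\ \mathrm{positive}}}\sgn(v)\,c_f(v,-Q(v))\,P_j\big(\nu(v),Q(v)-\nu(v)\big)\otimes\frac{\bar v_K}{v_K}.
\end{equation}
Moreover, there is an integer $N\geq1$, independent of $f$, such that $N\kappa(f)$ lies in the image of $\Ocal_F\otimes K^1$ whenever $f$ has integral coefficients.
\end{thm}

One element thus governs the periods at all the split places of $F$. Formula \eqref{factor} gives its valuation at every prime of $K$, and shows that only primes that are split over $F$ occur. By Baker's theorem \cite[Theorem 2.1]{Bak75}, logarithms of algebraic numbers that are linearly independent over $\Q$ are, together with $1$, linearly independent over $\overline\Q$. Hence $\reg_\mu$ is injective, and we obtain the following.

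\begin{cor}
The element $\kappa(f)$ is unique. The periods $I_1(f),\dots,I_s(f)$ are either all zero or all transcendental. They are transcendental if the sum \eqref{factor} has a nonzero valuation at some prime of $K$.
\end{cor}

\begin{rmk}
Let $V$ be a hermitian space of rank $n$ over a real quadratic field $K_0$. Its unitary group is $\GL_n(\R)$ at infinity, and its center gives a circle with coordinate $u$. Integrating $\frac{du}{u}\wedge\Phi^j$ along this circle gives a form on $\SL_n(\R)/\SO(n)$, which is the counterpart for outer forms of the lift of \cite{Bra25}. Its period over the torus of a totally real extension of $K_0$ is $\frac1n\sum_\mu I_\mu(f)$, so Theorem \ref{main} applies to it. The setting of \cite{Bra25} itself is the degenerate one $K=F\times F$, where the flat is not closed in $\D$.
\end{rmk}

\subsection{Two closed geodesics}
For $j\geq1$ the periods are absolutely convergent series (Proposition \ref{series}). In signature $(2,2)$ the result can be stated without theta lifts.

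Let $c_1,c_2\subset\HH$ be oriented geodesics joining the roots of integral binary quadratic forms of positive nonsquare discriminants $D_1,D_2$. Let $\Gamma_1,\Gamma_2\subset\SL_2(\Z)$ be their stabilizers as oriented geodesics. Let $\mathcal M_n$ be the set of integral $2\times2$ matrices of determinant $n$. If $\gamma c_2$ is disjoint from $c_1$, we put $\side(\gamma)=1$ or $-1$ according as it lies to the right or to the left of $c_1$. For a weakly holomorphic form $f=\sum c_f(n)e(n\tau)$ of weight $-2j$ on $\SL_2(\Z)$, we define
\[
G_{j+1,f}(c_1,c_2)=\sum_{n>0}c_f(-n)n^j\sum_{\substack{\gamma\in\Gamma_1\backslash\mathcal M_n/\Gamma_2\\ \gamma c_2\cap c_1=\emptyset}}\side(\gamma)\,\Qcal_j\big(\cosh d(c_1,\gamma c_2)\big),
\]
where $\Qcal_j$ is the Legendre function of the second kind and $d$ is the hyperbolic distance. If the geodesics are replaced by two points and the sign is dropped, this is, up to a constant, the higher Green function in the conjecture of Gross and Zagier.

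\begin{thm}\label{geodesics}
Let $j\geq1$, and suppose that $f$ has integral coefficients. Then
\[
(D_1D_2)^{j/2}\,G_{j+1,f}(c_1,c_2)=\frac1N\log|\alpha|
\]
for some $\alpha\in\Q(\sqrt{D_1},\sqrt{D_2})^\times$ and an integer $N\geq1$ that does not depend on $f$.
\end{thm}

For $j=0$ the summand $\Qcal_0(\cosh d)=\log\coth(d/2)$ is the one in Basmajian's identity \cite{Bas93}. The theorem may be seen as an arithmetic version of that identity in higher weight.

\begin{ex}
Take the forms $X^2-3Y^2$ and $X^2+XY-Y^2$, with $j=2$ and $f=E_8/\Delta$. Four double cosets give crossing geodesics, and the angles have cosine $\pm2/\sqrt{15}$. For a suitable orientation of $c_1$, formula \eqref{factor} gives
\[
G_{3,f}(c_1,c_2)=\frac15\log\frac{4+\sqrt5}{4-\sqrt5}+r_1\log\frac{1+\sqrt5}{2}+r_2\log(2+\sqrt3)
\]
with $r_1,r_2\in\Q$. The first terms of the series add up to about $1.407$, which suggests $(r_1,r_2)=(\frac{12}{5},0)$. This last identification is only numerical.
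\end{ex}

\subsection{Overview}
In Section \ref{sec2} we describe closed flats and integrate the kernel over them. The result is a theta series $\eta_\mu(\tau_1,\tau_2)$ of weight $-1$ in $\tau_1$. Its holomorphic companion appears in \cite{Bra24}. In Section \ref{sec3} we write $I_\mu(f)$ as a regularized integral of $f$ against $\eta_\mu$.

The main step is Section \ref{sec4}, where we construct a preimage of $\eta_\mu$ under the lowering operator. As in \cite{CL20} and \cite{Bra25}, we insert the coordinate $t_\mu$ in the theta integral. Since $t_\mu$ is multivalued on $T$, this leaves error terms supported on subtori of codimension one. We extend the theta forms to a compact quotient of $\HH^s$ in which these subtori bound, and cancel the errors by integrals over the bounding chains. The extension adapts the embedding trick of \cite[\S8]{Bor98} and the partition of unity of \cite{Li23}. For $F=\Q$ a preimage was constructed by Charollois and Li \cite{CL20}, and algebraicity in that case can also be deduced from their work.

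In Section \ref{sec5} we conclude with a Rankin--Cohen operator and Stokes' theorem, as in \cite{Via11,BEY21,Li23}. The unit part of $\kappa(f)$ comes out as a finite sum of intersection numbers with the bounding chains. We have no closed formula for it.

\section{Theta series and closed flats}\label{sec2}

\subsection{Differential forms}
Let $(\ ,\ )$ be the bilinear form with $(v,v)=2Q(v)$, and orient the tautological bundle on $\D$. Choose locally an oriented orthonormal frame $\mathbf n_1,\dots,\mathbf n_q$ of $z$ and an orthonormal frame $\mathbf p_1,\dots,\mathbf p_p$ of $z^\perp$. Put $u_l=(v,\mathbf n_l)$ and $\xi_\alpha=(v,\mathbf p_\alpha)$, so that $2Q(v)=|\xi|^2-|u|^2$. With the operators
\[
B_l=\frac{1}{\sqrt2}\sum_{\alpha=1}^p(d\mathbf n_l,\mathbf p_\alpha)\wedge\Big(\xi_\alpha-\frac{1}{2\pi}\frac{\partial}{\partial\xi_\alpha}\Big)
\]
we define
\[
\psi(z,v)=\frac{1}{\sqrt2}\sum_{l=1}^q(-1)^{l-1}u_l\,B_1\cdots\widehat{B_l}\cdots B_q\,e^{-\pi(|\xi|^2+|u|^2)},\qquad\psi^0=e^{2\pi Q(v)}\psi .
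\]
This does not depend on the frames. Up to a nonzero constant, it is the form $\psi$ of \cite{KM90} and \cite[\S4]{BF04}. Its coefficients are Hermite functions of degree $q-1$ in $\xi$ and of degree $1$ in $u$. By \cite[Theorem 4.1]{Bor98}, the series
\[
\Theta_\psi(z,\tau)=y\sum_{v\in\Lambda^\vee}\psi^0(z,\sqrt y\,v)\,e(Q(v)\tau)\,\ef_v
\]
has weight $k-2$ for $\rho_\Lambda$. Here $\ef_v\in\C[\Lambda^\vee/\Lambda]$ is the basis vector of the coset of $v$.

We extend the components $f_v$ by zero to all $v\in V$. Then $f$ is also a modular form for every sublattice of finite index in $\Lambda$, with the same lift.

\subsection{Theta series in several variables}
As in \cite{Zwe02}, we use the error function. Let
\[
E(u)=\sqrt2\int_0^ue^{-2\pi t^2}dt,\qquad g(u)=\tfrac12uE'(u),
\]
so that $E(\pm\infty)=\pm\frac12$. The lowering operator $L=-2iy^2\frac{\partial}{\partial\bar\tau}$ satisfies
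\begin{equation}\label{lowerE}
L\,E(\sqrt y\,u)=y\,g(\sqrt y\,u).
\end{equation}

\begin{lem}\label{theta}
Let $\Lambda$ be an even lattice, and let $\Lambda\otimes\R=\bigoplus_lV_l$ be an orthogonal decomposition in which each $V_l$ is positive definite or Lorentzian. Attach a variable $\tau_l\in\HH$, a form $\omega_l$ and a weight $k_l$ to each summand as follows.
\begin{itemize}
\item If $V_l$ is definite, take $\omega_l=1$ and $k_l=\frac12\dim V_l$.
\item Otherwise let $u_l=(v,\mathbf n_l)$, where $\mathbf n_l$ runs over the hyperbolic space of $V_l$. Take either $\omega_l=dE(\sqrt{y_l}u_l)$ and $k_l=\frac12\dim V_l$, or $\omega_l=y_lg(\sqrt{y_l}u_l)$ and $k_l=\frac12\dim V_l-2$.
\end{itemize}
Then $\sum_{v\in\Lambda^\vee}\big(\bigwedge_l\omega_l\big)\,e\big(\sum_lQ(v_l)\tau_l\big)\ef_v$ has weight $(k_l)_l$ and type $\rho_\Lambda$ for the simultaneous action of $\Mp_2(\Z)$ on the $\tau_l$.
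\end{lem}

\begin{proof}
For equal $\tau_l$ this is \cite[Theorem 4.1]{Bor98}, with a polynomial of degree $(0,0)$, $(1,0)$ or $(0,1)$ on each $V_l$. The proof by Poisson summation applies to distinct $\tau_l$ as well. Indeed, the summand is a product of functions on the $V_l$, and its Fourier transform is computed one factor at a time.
\end{proof}

\subsection{Closed flats}
The flat attached to $V_\R=H_0\oplus H_1\oplus\dots\oplus H_q$ consists of the planes spanned by one negative line in each of $H_1,\dots,H_q$.

\begin{lem}\label{structure}
If $A$ is closed, then $V$ has a decomposition \eqref{decomp}. The components of the $K_a\otimes\R$ at the split real places are $H_1,\dots,H_q$, and the other components are positive definite.
\end{lem}

\begin{proof}
The stabilizer of $A$ in $\mathrm{O}(\Lambda)$ has a torsion-free subgroup $\Gamma_A$ of finite index that acts on each $H_l$, $l\geq1$, through $\SO(1,1)^+$. It acts faithfully on $A$, as a lattice of translations. Choose $\gamma\in\Gamma_A$ whose $2q$ eigenvalues on $H_1\oplus\dots\oplus H_q$ are distinct. Then $\gamma$ is semisimple, and its other eigenvalues are exactly those of absolute value one.

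Let $P$ be an irreducible factor over $\Q$ of the characteristic polynomial that has a root off the unit circle. It is a simple factor. Suppose that $P$ is not reciprocal. Then no two of its roots are inverse to each other, and none lies on the unit circle. So $\ker P(\gamma)\otimes\R$ is a sum of isotropic lines in distinct planes $H_l$. The group $\Gamma_A$ preserves a lattice in this space, hence acts on it with determinant one. This is a nontrivial linear relation on the translation vectors, which is impossible.

Thus $\ker P(\gamma)$ is a line over the field $K=\Q[\gamma]/(P)$, and the adjoint involution on $K$ is $\gamma\mapsto\gamma^{-1}$. Its fixed field $F=\Q(\gamma+\gamma^{-1})$ is totally real, because each root of $P$ is real or of absolute value one. After the choice of a generator, the quadratic form on this line is $\tr_{F/\Q}(\lambda v\bar v)$ for some $\lambda\in F^\times$. These lines are orthogonal to each other and to the sum $V_+$ of the remaining primary components. The components at nonsplit places, and $V_+$, lie in $H_0$.
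\end{proof}

By Dirichlet's theorem, the rank of $\Ocal_{K_a}^1$ is the number of split real places of $F_a$. We let $U$ be any subgroup of finite index in $\prod_a\Ocal_{K_a}^1$ that is positive at all real places, preserves $\Lambda$ and acts trivially on $\Lambda^\vee/\Lambda$. Shrinking $U$ multiplies both $I_\mu(f)$ and the sum \eqref{factor} by the index.

We rescale the coordinates on $H_l\subset K_a\otimes\R$ so that $|a_l(v)/b_l(v)|=|\sigma_l(v/\bar v)|$ for $v\in K_a^\times$. We parametrize $A$ by the frames $\mathbf n_l,\mathbf p_l\in H_l$ for which
\begin{equation}\label{coords}
u_l=\frac{b_le^{t_l}-a_le^{-t_l}}{\sqrt2},\qquad\xi_l=\frac{b_le^{t_l}+a_le^{-t_l}}{\sqrt2}.
\end{equation}
The signs of the coordinates are chosen so that $\mathbf n_1,\dots,\mathbf n_q$ is positively oriented, and $A$ is oriented by $dt_1\wedge\dots\wedge dt_q$. A unit $\epsilon\in U$ translates $t_l$ by $\log\sigma_l(\epsilon)$. Since $d\mathbf n_l=\mathbf p_l\,dt_l$ on $A$, we have
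\begin{equation}\label{psiA}
\psi^0|_A=\sum_{l=1}^q(-1)^{l-1}g(u_l)\bigwedge_{l'\neq l}dE(u_{l'}).
\end{equation}

We call $v\in V$ \emph{regular} if its components in $K_1,\dots,K_r$ are all nonzero. If $v$ is not regular, then some $u_l$ vanishes identically on $A$, and so does \eqref{psiA}. If $v$ is regular, then all $a_l,b_l$ are nonzero and we put
\[
t_l(v)=\tfrac12\log|a_l(v)/b_l(v)| .
\]
In that case the map $u\colon A\to\R^q$ has a zero only if $v$ is positive. The zero is then $t(v)$, and it is nondegenerate of sign $\sgn(v)$.

We say that $v$ is \emph{of type $\mu$} if $Q_\mu(v)<0$ and $Q_l(v)>0$ for the other $l\in\{1,\dots,q\}$. Fix a norm on $V_\R$. Moving $t(v)$ into a compact fundamental domain shows that the $U$-orbits have representatives with
\begin{equation}\label{size}
\|v\|^2\asymp Q(v)\quad(v\text{ positive}),\qquad\|v\|^2\asymp Q(v)+2|Q_\mu(v)|\quad(v\text{ of type }\mu).
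\end{equation}

\subsection{The integral of the kernel}\label{kernel}
Fix $\mu$. We attach a variable $\tau_1$ to $H_\mu$ and a variable $\tau_2$ to its orthogonal complement. Put $y_{(\mu)}=y_1$ and $y_{(l)}=y_2$ for $l\neq\mu$, and let
\begin{equation}\label{forms}
\begin{gathered}
\varphi_v=\bigwedge_{l=1}^qdE(\sqrt{y_{(l)}}\,u_l),\qquad
\psi_{v,l}=(-1)^{l-1}y_{(l)}\,g(\sqrt{y_{(l)}}\,u_l)\bigwedge_{l'\neq l}dE(\sqrt{y_{(l')}}\,u_{l'}),\\
\qbf^v=e\big(Q_\mu(v)\tau_1+(Q(v)-Q_\mu(v))\tau_2\big).
\end{gathered}
\end{equation}
We obtain differential forms on $T$,
\[
\Omega=\sum_{v\in\Lambda^\vee}\varphi_v\,\qbf^v\ef_v,\qquad\Psi_l=\sum_{v\in\Lambda^\vee}\psi_{v,l}\,\qbf^v\ef_v .
\]
By \eqref{psiA}, the restriction of $\Theta_\psi$ to $T$ is $\sum_l\Psi_l(\tau,\tau)$. Since $dE(u_\mu)$ is a multiple of $dt_\mu$, we have
\begin{equation}\label{wedgezero}
dt_\mu\wedge\Psi_l=0\qquad\text{for }l\neq\mu .
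\end{equation}

\begin{prop}\label{eta}
The functions $\vartheta_\mu=\int_T\Omega$ and $\eta_\mu=\int_Tdt_\mu\wedge\Psi_\mu$ have weights $(1,k-1)$ and $(-1,k-1)$. Their expansions are
\[
\vartheta_\mu=\sum_{\substack{v\in U\backslash\Lambda^\vee\\ \mathrm{positive}}}\sgn(v)\,\qbf^v\ef_v,\qquad
\eta_\mu=-\frac{y_1}{2}\sum_{\substack{v\in U\backslash\Lambda^\vee\\ \mathrm{type}\ \mu}}\sgn(v)\,e^{-4\pi|Q_\mu(v)|y_1}\,\qbf^v\ef_v .
\]
In particular $\delta_1\eta_\mu=0$, where $\delta_1$ is the raising operator in $\tau_1$.
\end{prop}

\begin{proof}
The weights are given by Lemma \ref{theta}. Only regular vectors contribute, and $U$ acts freely on them. We unfold to integrals over $A$, which are products of integrals in one variable. First,
\[
\int_\R dE(\sqrt y\,u)=\tfrac12(\sgn a+\sgn b).
\]
Next consider $\int_\R yg(\sqrt y\,u)\,dt$. If $ab>0$, then $u$ is an odd function of $t-t(v)$ and the integral is zero. If $ab<0$, then $u=-\sgn(a)\sqrt{2|ab|}\cosh(t-t(v))$. Taking $\sinh(t-t(v))$ as the variable, we find the value $-\frac y2\sgn(a)e^{-4\pi|ab|y}$. This proves the expansions. They show that $\eta_\mu/y_1$ is antiholomorphic in $\tau_1$, which in weight $-1$ means $\delta_1\eta_\mu=0$.
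\end{proof}

\section{The regularized lift}\label{sec3}

Choose $n_0>0$ such that $c_f(v,n)=0$ for $n<-n_0$. Recall that $c_f(v,n)=O(e^{C\sqrt{|n|}})$; see \cite[\S3]{BF04}. We have $|u|^2=\frac12(|\xi|^2+|u|^2)-Q(v)$. Hence for $z$ in a compact set there is $c>0$ such that
\begin{equation}\label{major}
|u|^2\geq c\|v\|^2-n_0\qquad\text{whenever }Q(v)\leq n_0 .
\end{equation}

\subsection{Convergence and integrability}
We write $\eta_\mu^\Delta(\tau)=\eta_\mu(\tau,\tau)$.

\begin{prop}\label{seesaw}
The limit \eqref{lift} exists for every $z\in\D$. It is smooth outside the cycles $\{z\perp v\}$ with $Q(v)>0$ and $c_f(v,-Q(v))\neq0$. Its restriction to $T$ is integrable, and
\begin{equation}\label{seesaweq}
I_\mu(f)=\lim_{Y\to\infty}\int_{\Fcal_Y}\langle(-\delta)^jf,\eta_\mu^\Delta\rangle\dxdy=\lim_{Y\to\infty}\int_{\Fcal_Y}\langle f,\delta^j\eta_\mu^\Delta\rangle\dxdy .
\end{equation}
\end{prop}

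\begin{proof}
The integral over $\Fcal_1$ is smooth in $z$. After integration in $x$, the remaining part is
\[
\int_1^Y\sum_{Q(v)\leq n_0}c(v,y)\,\psi^0(z,\sqrt y\,v)\,\frac{dy}{y},
\]
where $c(v,y)$ is $c_f(v,-Q(v))$ times a polynomial in $Q(v)$ and $1/y$. By \eqref{major}, once finitely many terms are removed, the sum and its derivatives in $z$ decay exponentially in $y$, uniformly on a given compact set. Each of the finitely many terms vanishes at the points where $u=0$, and decays exponentially at the other points. This proves the first two claims.

On $A$ only regular vectors contribute. By \eqref{psiA}, each of the finitely many terms is bounded on compact subsets of $A$ by a multiple of
\[
\int_1^\infty y^{q/2}|u|\,e^{-2\pi y|u|^2}\frac{dy}{y}\ll|u|^{1-q}.
\]
This is locally integrable, since the zeros of $u\colon A\to\R^q$ are nondegenerate. By dominated convergence we can integrate over $T$ first. With \eqref{wedgezero}, this gives the first equality in \eqref{seesaweq}.

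If $H$ has weight $-2$, then $y^{-2}\delta H=\partial(y^{-2}H)$. By Stokes' theorem, $\int_{\Fcal_Y}\delta H\,\dxdy$ is a constant times $Y^{-2}\int_{-1/2}^{1/2}H(x+iY)dx$. We apply this to $H=\langle\delta^af,\delta^b\eta_\mu^\Delta\rangle$ with $a+b=j-1$. Its constant term is a sum over the orbits of type $\mu$ with $Q(v)\leq n_0$. Each summand is $c_f(v,-Q(v))e^{-4\pi|Q_\mu(v)|Y}$ times a factor of polynomial growth. By \eqref{size} the sum tends to zero exponentially, and the second equality follows.
\end{proof}

\subsection{A series for the periods}

\begin{prop}\label{series}
For $j\geq1$ we have the absolutely convergent expansion
\[
I_\mu(f)=-\frac12\sum_{n>0}\ \sum_{\substack{v\in U\backslash\Lambda^\vee\ \mathrm{of\ type}\ \mu\\ Q(v)=n}}\sgn(v)\,c_f(v,-n)\int_0^n\frac{t^{k+j-2}(n-t)^j}{(t+|Q_\mu(v)|)^{k+j-1}}\,dt .
\]
\end{prop}

\begin{proof}
For $n>0$ and $0\leq b\leq j$, put $a=k+2j-1-b$ and
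\[
\phi_{n,b}(\tau)=e(-n\tau)\frac{(4\pi y)^a}{\Gamma(a)}\int_0^nt^{a-1}(n-t)^be^{-4\pi yt}dt .
\]
An integration by parts gives $-\delta\phi_{n,b}=\phi_{n,b+1}$ in weight $2-k-2j+2b$. The function $\phi_{n,0}$ is the seed of the harmonic Poincar\'e series with principal part $e(-n\tau)$. As $f$ has negative weight, it is the Poincar\'e series of $\sum_{v,n>0}c_f(v,-n)\phi_{n,0}\ef_v$, summed modulo the full stabilizer of $\infty$; see \cite[\S1.3]{Bru02}. So $(-\delta)^jf$ is the Poincar\'e series obtained on replacing $\phi_{n,0}$ by $\phi_{n,j}$.

The function $y^{k/2-1}|\eta_\mu^\Delta|$ is bounded on $\HH$, and $\phi_{n,j}=O(y^{k+j-1})$ as $y\to0$. Since $k/2+j>1$, we can unfold the first integral in \eqref{seesaweq} to the strip $|x|\leq\frac12$, $0<y\leq Y$. We insert the expansion of $\eta_\mu$ and use
\[
\int_0^\infty\phi_{n,j}(\tau)e(n\tau)\,e^{-4\pi my}\frac{dy}{y}=\int_0^n\frac{t^{k+j-2}(n-t)^j}{(t+m)^{k+j-1}}\,dt=O(m^{1-k-j}).
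\]
By \eqref{size}, the orbits with $Q(v)=n$ and $|Q_\mu(v)|\leq X$ are represented by lattice points on a quadric in a ball of radius $O(\sqrt X)$ in $\R^{2k}$. There are $O(X^{k-1/2})$ such points. Hence the series converges absolutely, which also justifies the termwise integration.
\end{proof}

\section{A preimage under the lowering operator}\label{sec4}

Let $K/F$ and $H_1,\dots,H_s$ be as in Theorem \ref{main}, and put $d=[F:\Q]$. In this section we assume that $\Lambda=\Lambda_K\oplus\Lambda^\perp$, where $\Lambda_K\subset K$ is an $\Ocal_F$-module and $\Lambda^\perp\subset K^\perp$. We also assume that $U=U_K\times U^\perp$. Accordingly $A=A_K\times A^\perp$ and $T=T_K\times T^\perp$, with $A_K\simeq\R^s$. None of the choices made below depends on $\mu\leq s$ or on $f$.

\subsection{Extension of the theta forms}
For a totally positive $\beta\in\Ocal_F$, consider the ternary quadratic space over $F$
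\[
W=K\oplus F,\qquad Q_F(v,m)=\lambda v\bar v+\beta m^2 .
\]
It has signature $(2,1)$ at $\sigma_1,\dots,\sigma_s$ and is positive definite at the other places. Its symmetric space $\Hcal$ is a product of $s$ hyperbolic planes, and contains $A_K$ as a product of $s$ geodesics. Let $M=\Ocal_F$, with the even quadratic form $Q(m)=\tr(\beta m^2)$. Let $\theta_M=\sum_{m\in M^\vee}e(Q(m)\tau)\ef_m$ be its theta series.

\begin{lem}\label{inverse}
If all conjugates of $\beta$ are large enough, there is a weakly holomorphic form $h$ of weight $-d/2$ for $\bar\rho_M$ such that $\langle h,\theta_M\rangle=1$. It can be chosen invariant under $\mathrm{O}(M^\vee/M)$, with rational coefficients of bounded denominator.
\end{lem}

\begin{proof}
For large $\beta$, the component $\theta_0$ of $\theta_M$ satisfies $|\theta_0-1|<1$ on the fundamental domain. So the translates under $\SL_2(\Z)$ of the modular function $\theta_0^{24}\Delta^{-d}$ have no common zero on $\HH$. They generate the unit ideal in the coordinate ring of an affine modular curve. Taking traces, we find a modular function $b$, holomorphic on $\HH$, such that $b\,\theta_0^{24}\Delta^{-d}$ has trace $1$ in level one.

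Let $h$ be the average of the finitely many translates of $b\,\theta_0^{23}\Delta^{-d}\ef_0$ under $\Mp_2(\Z)$, acting in weight $-d/2$ and type $\bar\rho_M$. Then $\langle h,\theta_M\rangle$ is a nonzero constant, which we scale to $1$. The group $\mathrm{O}(M^\vee/M)$ fixes $\ef_0$ and commutes with $\bar\rho_M$, so it fixes $h$.

By McGraw's theorem \cite{McG03}, weakly holomorphic forms for a Weil representation have a basis with integral coefficients. Applying a $\Q$-linear projection $\C\to\Q$ to the coefficients of $h$ therefore gives a form with all the required properties.
\end{proof}

For $w=(v,m)\in\Lambda^\vee\oplus M^\vee$ we define functions $u_1,\dots,u_q$ on $\Hcal\times A^\perp$. For $l\leq s$, let $u_l$ be the pairing of $(v_K,m)\in W$ with the unit negative vector given by the $l$-th factor of $\Hcal$, on the sheet that contains the vectors $\mathbf n_l$ of \eqref{coords}. For $l>s$ we keep \eqref{coords}. Put $Q(w)=Q(v)+Q(m)$ and $Q_\mu(w)=\sigma_\mu(\nu(v)+\beta m^2)$. Then \eqref{forms} defines $\varphi_w$, $\psi_{w,l}$ and $\qbf^w$. Let
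\[
R(\tau_1,\tau_2)=\sum_{m\in M^\vee}h_m(\tau_2)\,\qbf^{(0,m)} .
\]
This is a holomorphic function of weight $(\frac12,-\frac12)$, and $R(\tau,\tau)=1$. On the neighbourhood $\{R\neq0\}$ of the diagonal we define
\[
\widetilde\Omega=\frac1R\sum_{w=(v,m)}h_m(\tau_2)\,\varphi_w\,\qbf^w\ef_v,\qquad
\widetilde\Psi_l=\frac1R\sum_{w=(v,m)}h_m(\tau_2)\,\psi_{w,l}\,\qbf^w\ef_v .
\]
By Lemma \ref{theta}, the form $\widetilde\Omega$ has weight $(1,k-1)$ for $\rho_\Lambda$. On $A$ the functions $u_l$ do not depend on $m$, so the sum over $m$ cancels against $R$. Together with \eqref{lowerE}, this gives
\begin{equation}\label{extend}
\widetilde\Omega|_A=\Omega,\qquad\widetilde\Psi_l|_A=\Psi_l,\qquad
L_1\widetilde\Omega=d\widetilde\Psi_\mu,\qquad L_2\widetilde\Omega=\sum_{l\neq\mu}d\widetilde\Psi_l ,
\end{equation}
where $L_1,L_2$ are the lowering operators in $\tau_1,\tau_2$.

\subsection{Bounding chains}
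Given a basis $\epsilon_1,\dots,\epsilon_s$ of $U_K$, let $\Pi\subset A_K$ be a translate of the parallelepiped that it spans. We choose the translate so that its boundary avoids the countably many points $t(v)$ with $v\in K^\times$. We choose a fundamental parallelepiped $\Pi^\perp\subset A^\perp$ in the same way. We have
\[
\partial\Pi=\sum_{b=1}^s(\epsilon_b-1)S_b
\]
for suitably oriented faces $S_b$. Each $S_b$ is an $(s-1)$-cycle in $T_K$.

\begin{lem}\label{chains}
One can choose $\beta$ as in Lemma \ref{inverse}, and shrink $U_K$, in such a way that there are smooth $s$-chains $C_1,\dots,C_s$ in $\Hcal$, with rational coefficients, satisfying
\begin{equation}\label{bound}
\int_{C_b\times T^\perp}d\widetilde\Psi_l=\int_{S_b\times T^\perp}\Psi_l\qquad\text{for all }b,\ l\text{ and }\mu .
\end{equation}
If $s=1$, then $C_1$ is a path. If $s\geq2$, then for every $w=(v,m)$ with $v_K\notin\Lambda_K$, the map $(u_1,\dots,u_s)$ has only interior and nondegenerate zeros on each simplex of $C_b$.
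\end{lem}

\begin{proof}
\emph{The case $s\geq2$.} Choose a prime $\mathfrak p$ of $F$ that is inert in $K$, and a totally positive $\beta\in\Ocal_F$ such that $-\beta/\lambda$ is not a norm from $K_{\mathfrak p}$. Then $W$ is anisotropic. Multiplying $\beta$ by the square of a large integer, we may apply Lemma \ref{inverse}.

Let $\Gamma_W$ be a torsion-free subgroup of finite index in the group of $F$-linear isometries of $\Lambda_K\oplus M$. We take it in the identity component at each real place, and acting trivially on the discriminant group. It preserves $\widetilde\Omega$ and the $\widetilde\Psi_l$. We replace $U_K$ by $U_K\cap\Gamma_W$.

The spin group of $W$ is the norm one group of a quaternion division algebra over $F$ that is split at exactly $s$ real places. So $\Gamma_W$ is an irreducible cocompact lattice in $\mathrm{PSL}_2(\R)^s$. For such a lattice, the theorem of Matsushima--Shimura \cite{MS63} says that in every degree different from $s$, the real cohomology of $\Gamma_W\backslash\Hcal$ is spanned by products of the area forms of the factors. Each area form vanishes on $A_K$, which is a product of geodesics. Since $s-1>0$, every class of degree $s-1$ has integral zero over $S_b$. Hence $S_b$ is the boundary of a rational chain in $\Gamma_W\backslash\Hcal$. We lift its simplices to $\Hcal$ to get $C_b$, and \eqref{bound} follows from Stokes' theorem.

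The vectors $w$ with $v_K\notin\Lambda_K$ form a countable set, stable under $\Gamma_W$. For each of them, $0$ is a regular value of $(u_1,\dots,u_s)\colon\Hcal\to\R^s$. The zero set meets $A_K$ at most in the point $t(v_K)$, so it avoids $S_b$. A generic perturbation of the chain in $\Gamma_W\backslash\Hcal$, relative to its boundary, is transverse to all these zero sets.

\emph{The case $s=1$.} Now $S_1$ is a point, up to sign, and it does not bound. We construct a point $z_*\in\Hcal$ such that every $\widetilde\Psi_l$ vanishes on $\{z_*\}\times T^\perp$. A suitably oriented path between $z_*$ and $S_1$ then satisfies \eqref{bound}.

Let $\mathfrak d$ be the different of $F$ and $D_F\in\mathfrak d$ its discriminant. Choose $\beta_0\in\Ocal_F$ that is negative at $\sigma_1$, and large and positive at the other places. Choose $v_0\in2D_F\beta_0\Lambda_K$ with $\sigma_1(\nu(v_0))<0$. We multiply $v_0$ by an element of $\Ocal_F$ that is very large at $\sigma_1$ and very small at the other places. Then
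\[
\beta=\beta_0-\nu(v_0)
\]
is large and positive at every place. Since $\nu(\Lambda_K)\subset\frac12\mathfrak d^{-1}$, we have $\beta\in\beta_0\Ocal_F$. The vector $w_0=(v_0,1)\in W$ has $Q_F(w_0)=\beta_0$. With $B$ the $F$-bilinear form of $Q_F$, the reflection in $w_0$ is
\[
\varrho(w)=w-\beta_0^{-1}B(w,w_0)\,w_0 .
\]
For $v\in\Lambda_K^\vee$ we have $B(v,w_0)\in\beta_0\Ocal_F$, so $\varrho(v)\equiv v$ modulo $\Lambda_K\oplus M$. For $m\in M^\vee$ we have $B(m,w_0)=2\beta m\in\mathfrak d^{-1}$, so $\varrho(m)\equiv(1-2\beta/\beta_0)m$ modulo $\Lambda_K$. Hence $\varrho$ preserves $\Lambda_K\oplus M$. On the discriminant group it is the identity of $\Lambda_K^\vee/\Lambda_K$ times an element of $\mathrm{O}(M^\vee/M)$. By Lemma \ref{inverse}, it preserves the function $w\mapsto h_m(\tau_2)\qbf^w\ef_v$.

Let $z_*$ be the negative line spanned by $w_0$ at $\sigma_1$. At this point $u_1(\varrho w)=-u_1(w)$. Since $g$ is odd, $\widetilde\Psi_1$ vanishes on $\{z_*\}\times T^\perp$. The other $\widetilde\Psi_l$ vanish there because they contain the factor $du_1$.
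\end{proof}

\subsection{The preimage}
Near the diagonal of $\HH^2$ we define
\begin{equation}\label{G}
G_\mu(\tau_1,\tau_2)=\int_{\Pi\times T^\perp}t_\mu\,\Omega-\sum_{b=1}^s\log\sigma_\mu(\epsilon_b)\int_{C_b\times T^\perp}\widetilde\Omega .
\end{equation}

\begin{prop}\label{preimage}
The function $G_\mu$ has weight $(1,k-1)$ for $\rho_\Lambda$, and
\[
L_1G_\mu=-\eta_\mu,\qquad L_2G_\mu=0 .
\]
\end{prop}

\begin{proof}
Both integrands have weight $(1,k-1)$. The form $\Psi_l$ is $U$-invariant, while $\epsilon_b$ translates $t_\mu$ by $\log\sigma_\mu(\epsilon_b)$. Stokes' theorem gives
\[
\int_{\Pi\times T^\perp}t_\mu\,d\Psi_l=\sum_b\log\sigma_\mu(\epsilon_b)\int_{S_b\times T^\perp}\Psi_l-\int_Tdt_\mu\wedge\Psi_l .
\]
We apply $L_1$ and $L_2$ to \eqref{G} and use \eqref{extend}. By \eqref{bound} the sums over $b$ cancel, and we are left with
\[
L_1G_\mu=-\int_Tdt_\mu\wedge\Psi_\mu,\qquad L_2G_\mu=-\sum_{l\neq\mu}\int_Tdt_\mu\wedge\Psi_l .
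\]
The first expression is $-\eta_\mu$. The second is zero by \eqref{wedgezero}.
\end{proof}

\section{Period over a flat}\label{sec5}

\subsection{Two lemmas}
For a function $G$ that is smooth near the diagonal, let
\[
\Ccal_jG(\tau)=\big(P_j(\partial_1,\partial_2)G\big)(\tau,\tau).
\]
This is the Rankin--Cohen operator for the weights $(1,k-1)$. It is unchanged if $\partial_1,\partial_2$ are replaced by the raising operators $\delta_1,\delta_2$, and it maps weight $(1,k-1)$ to weight $k+2j$; see \cite[\S2.2]{Li23}. The next lemma is a variant of an identity used there.

\begin{lem}\label{RC}
If $L_2G=0$ and $\delta_1L_1G=0$, then $L\,\Ccal_jG=\delta^j\big((L_1G)^\Delta\big)$.
\end{lem}

\begin{proof}
On the diagonal, $L$ acts as $L_1+L_2$ and $\delta$ acts as $\delta_1+\delta_2$. In weight $w$ we have
\[
L\delta^n=\delta^nL+\frac{n(w+n-1)}{4\pi}\delta^{n-1}.
\]
Let $c_n$ be the coefficient of $X^nY^{j-n}$ in $P_j$. The commutator terms give $\delta_1^n\delta_2^{j-1-n}G$ with the coefficient
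\[
\frac{1}{4\pi}\big(c_{n+1}(n+1)^2+c_n(j-n)(k+j-2-n)\big)=0 .
\]
So $L\,\Ccal_jG$ is the restriction of $\sum_nc_n\delta_1^n\delta_2^{j-n}L_1G=\delta_2^jL_1G=(\delta_1+\delta_2)^jL_1G$.
\end{proof}

\begin{lem}\label{gauss}
Let $\Sigma$ be a compact oriented polytope of dimension $n$, and let $\phi$ be a smooth function on it. Let $u\colon\Sigma\to\R^n$ be a smooth map whose zeros are interior and nondegenerate. Put
\[
J(y_1,\dots,y_n)=\int_\Sigma\phi\bigwedge_{l=1}^ndE(\sqrt{y_l}\,u_l).
\]
As $y_1=\dots=y_n\to\infty$, the function $J$ tends to $\sum_{u(P)=0}\sgn(\det d_Pu)\,\phi(P)$, and its partial derivatives of positive order tend to $0$.
\end{lem}

\begin{proof}
Outside a neighbourhood of the zeros, the integrand and its derivatives in the $y_l$ are exponentially small. By a partition of unity we may assume that $\phi$ is supported near a single zero $P$, where $u$ is a system of coordinates. After rescaling these coordinates,
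\[
J=\sgn(\det d_Pu)\int_{\R^n}\phi\Big(\frac{u_1}{\sqrt{y_1}},\dots,\frac{u_n}{\sqrt{y_n}}\Big)\prod_lE'(u_l)\,du .
\]
Both claims follow by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Write $\kappa_0(f)$ for the right-hand side of \eqref{factor}, taken modulo $F\otimes\Ocal_K^1$. The sum is finite by \eqref{size}.

\emph{Step 1: we may assume that $f_v=0$ whenever $v_K=0$.} The function $\langle f,\Ccal_j\vartheta_\mu\rangle$ is a weakly holomorphic form of weight $2$ and level one. Its constant term is therefore zero. By Proposition \ref{eta}, this says that
\begin{equation}\label{degree}
\sum_{v\in U\backslash\Lambda^\vee\ \mathrm{positive}}\sgn(v)\,c_f(v,-Q(v))\,P_j\big(\nu(v),Q(v)-\nu(v)\big)=0 .
\end{equation}
By weak approximation there is $\zeta\in K^1$ that is negative at $\sigma_1$ and positive at $\sigma_2,\dots,\sigma_s$. We let it act trivially on $K^\perp$ and put $f^\zeta_v=f_{\zeta v}$. This is a modular form for the lattice $\zeta^{-1}\Lambda$. We have $\sgn(\zeta v)=-\sgn(v)$ and $Q_l(\zeta v)=Q_l(v)$. So $I_\mu(f^\zeta)=-I_\mu(f)$ by Propositions \ref{eta} and \ref{seesaw}.

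The substitution $v\mapsto\zeta^{-1}v$ multiplies $\bar v_K/v_K$ by $\zeta^2$. By \eqref{degree}, we also have $\kappa_0(f^\zeta)=-\kappa_0(f)$. We can therefore replace $f$ by $\frac12(f-f^\zeta)$, whose components vanish when $v_K=0$.

We now pass to a sublattice of $\Lambda\cap\zeta^{-1}\Lambda$, and shrink $U$, so that Section \ref{sec4} applies. Then $f_v=0$ whenever $v_K\in\Lambda_K$.

\emph{Step 2: Stokes' theorem.} Propositions \ref{eta} and \ref{preimage} show that Lemma \ref{RC} applies to $G_\mu$. It gives $L\,\Ccal_jG_\mu=-\delta^j\eta_\mu^\Delta$. Since $f$ is holomorphic on $\HH$, the invariant $1$-form $\langle f,\Ccal_jG_\mu\rangle d\tau$ has exterior derivative $\langle f,\delta^j\eta_\mu^\Delta\rangle\dxdy$. Proposition \ref{seesaw} then gives
\begin{equation}\label{CT}
I_\mu(f)=-\lim_{Y\to\infty}\int_{-1/2}^{1/2}\langle f,\Ccal_jG_\mu\rangle(x+iY)\,dx .
\end{equation}
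We treat the terms of \eqref{G} separately, and integrate over $\Pi^\perp$ in place of $T^\perp$.

\emph{Step 3: the parallelepiped.} The first term of \eqref{G} is $\sum_vJ_v\qbf^v\ef_v$, where $v$ is regular and $J_v(y_1,y_2)=\int_{\Pi\times\Pi^\perp}t_\mu\varphi_v$. Its contribution to the integral in \eqref{CT} is
\[
\sum_vc_f(v,-Q(v))\,\Big[P_j\Big(Q_\mu(v)-\frac{1}{4\pi}\frac{\partial}{\partial y_1},\ Q(v)-Q_\mu(v)-\frac{1}{4\pi}\frac{\partial}{\partial y_2}\Big)J_v\Big](Y,Y).
\]
By \eqref{major}, the sum over the vectors outside a finite set tends to $0$. We apply Lemma \ref{gauss} to the others. The derivatives of $J_v$ tend to $0$. The function $J_v$ tends to $\sgn(v)t_\mu(v)$ if $v$ is positive and $t(v)\in\Pi\times\Pi^\perp$, and to $0$ otherwise.

Each $U$-orbit of positive vectors has exactly one member with $t(v)\in\Pi\times\Pi^\perp$. Moreover $Q_\mu(v)=\sigma_\mu(\nu(v))$ and $t_\mu(v)=\frac12\log|\sigma_\mu(v_K/\bar v_K)|$. So the first term contributes $\reg_\mu(\kappa_1)$ to $I_\mu(f)$, where $\kappa_1\in F\otimes K^1$ is the sum \eqref{factor} formed with these representatives.

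\emph{Step 4: the chains.} Fix $b$ and put $J_w(y_1,y_2)=\int_{C_b\times\Pi^\perp}\varphi_w$. By the Leibniz rule,
\begin{equation}\label{leibniz}
\Ccal_j\int_{C_b\times T^\perp}\widetilde\Omega=\sum_{a+a'\leq j}\ \sum_{w=(v,m)}H_{m,a,a'}(\tau)\,\big[\partial_1^a\partial_2^{a'}(J_w\qbf^w)\big](\tau,\tau)\,\ef_v .
\end{equation}
Here $H_{m,a,a'}$ is a rational linear combination of derivatives of $h_m(\tau_2)/R$, restricted to the diagonal. Since $R(\tau,\tau)=1$, it is a polynomial in the derivatives of $h_m$ and in the series
\[
(\partial_1^a\partial_2^{a'}R)(\tau,\tau)=\sum_{m,n}c_h(m,n)\,\sigma_\mu\Big((\beta m^2)^a\big(n+Q(m)-\beta m^2\big)^{a'}\Big)\,e\big((n+Q(m))\tau\big).
\]
So the finitely many functions $f_vH_{m,a,a'}$ are holomorphic on $\HH$ and have finite principal parts. In particular, their $n$-th Fourier coefficients are $O(e^{|n|})$. These coefficients are the images under $\sigma_\mu$ of elements of $F$ that do not depend on $\mu$.

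We pair \eqref{leibniz} with $f$ and integrate in $x$. Only vectors $w$ with $Q(w)$ bounded above remain. The estimate \eqref{major}, for the lattice $\Lambda\oplus M$, holds on the compact support of $C_b\times\Pi^\perp$. As in Step 3, only finitely many $w$ contribute to the limit.

By Step 1 these vectors have $v_K\notin\Lambda_K$. We can also assume that $v$ is regular, since otherwise $\varphi_w=0$. The integral $J_w$ is the product of an integral over $C_b$ and one over $\Pi^\perp$. Lemma \ref{gauss} applies to the second factor. If $s\geq2$, it applies to each simplex of $C_b$ by Lemma \ref{chains}. If $s=1$, the first factor is a difference of two values of $E(\sqrt{y_1}u_1)$. It tends to an element of $\frac12\Z$, and its derivatives tend to $0$.

In all cases $J_w$ tends to a rational number that does not depend on $\mu$, and its derivatives tend to $0$. Since $Q_\mu(w)=\sigma_\mu(\nu(v)+\beta m^2)$, we obtain
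\[
\lim_{Y\to\infty}\int_{-1/2}^{1/2}\Big\langle f,\Ccal_j\int_{C_b\times T^\perp}\widetilde\Omega\Big\rangle(x+iY)\,dx=\sigma_\mu(r_b)
\]
for an element $r_b\in F$ that does not depend on $\mu$. By \eqref{G} and \eqref{CT}, we have $I_\mu(f)=\reg_\mu(\kappa(f))$ with
\begin{equation}\label{kappa}
\kappa(f)=\kappa_1+\sum_{b=1}^sr_b\otimes\epsilon_b .
\end{equation}

It remains to bound the denominators. The coefficients in \eqref{kappa} are finite linear combinations of the $c_f(v,n)$. The multipliers are built from the coefficients of $P_j$ and of $h$, the values of the quadratic forms on $\Lambda^\vee\oplus M^\vee$, and the limits of the $J_w$, by polynomial expressions of bounded degree. Each of these has bounded denominator. The reductions in Step 1 introduce a fixed denominator as well. This gives the integer $N$. \qed

\subsection{Proof of Theorem \ref{geodesics}}
Take $V=\mathrm{Mat}_2(\Q)$ with $Q=\det$ and the unimodular lattice $\Lambda=\mathrm{Mat}_2(\Z)$, so that $k=2$. Let $g_1,g_2\in\SL_2(\R)$ map the upward imaginary axis to $c_1,c_2$. We define a flat $A$ by the coordinates
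\[
g_1^{-1}vg_2=\begin{pmatrix}b_1&a_2\\-b_2&a_1\end{pmatrix},\qquad\det v=a_1b_1+a_2b_2 .
\]
Let $U\simeq\Z^2$ be the group of pairs of matrices with positive eigenvalues in $\Gamma_1\times\Gamma_2$, acting by $v\mapsto\gamma_1v\gamma_2^{-1}$. It acts cocompactly on $A$, so $A$ is closed. It generates the algebra $\Q(\sqrt{D_1})\otimes\Q(\sqrt{D_2})$, on which the adjoint involution conjugates both factors. If $D_1D_2$ is not a square, then $V=K$ is a biquadratic field and $F=\Q(\sqrt{D_1D_2})$. Otherwise $V$ is a sum of two copies of $\Q(\sqrt{D_1})$, with $F_1=F_2=\Q$.

Let $\det v=n>0$. The geodesic $g_1^{-1}vc_2$ has endpoints $a_2/a_1$ and $-b_1/b_2$. If $Q_1(v)Q_2(v)=0$, then $vc_2$ and $c_1$ share an endpoint, so they coincide by Galois conjugation. Hence $vc_2$ is disjoint from $c_1$ exactly when $v$ is of type $\mu$ for $\mu=1$ or $2$. In that case
\[
\side(v)=\sgn(v),\qquad\cosh d(c_1,vc_2)=\frac{|Q_1(v)-Q_2(v)|}{n}=1+\frac{2|Q_\mu(v)|}{n}.
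\]
The classical formula $\Qcal_j(z)=2^{-j-1}\int_{-1}^1(1-t^2)^j(z-t)^{-j-1}dt$ gives
\[
\int_0^n\frac{t^j(n-t)^j}{(t+m)^{j+1}}\,dt=2n^j\Qcal_j\Big(1+\frac{2m}{n}\Big).
\]
Each double coset consists of the two orbits $\pm Uv$. By Proposition \ref{series},
\[
I_1(f)+I_2(f)=-2\,G_{j+1,f}(c_1,c_2).
\]
If $D_1D_2$ is a square, the result now follows from Theorem \ref{main}.

Otherwise, let $c\mapsto c'$ be the conjugation of $F$. It is enough to show that the coefficients in \eqref{kappa} can be chosen with $c'=(-1)^jc$, for then they lie in $(D_1D_2)^{j/2}\Q$. For $k=2$ we have $P_j(Y,X)=(-1)^jP_j(X,Y)$, and $Q(v)-\nu(v)=\nu(v)'$. This settles the coefficients of $\kappa_1$.

For the $r_b$, note that the proof of Theorem \ref{main} works equally well with $h_m(\tau_1)$ in place of $h_m(\tau_2)$ in the definitions of $R$, $\widetilde\Omega$ and $\widetilde\Psi_l$. The operators $\partial_1$ and $\partial_2$ multiply each $\qbf^w$ by conjugate elements of $F$. So in Step 4 this change amounts to conjugating the coefficients and exchanging $\partial_1$ with $\partial_2$. It replaces $r_b$ by $(-1)^jr_b'$. Averaging the two expressions for the periods gives coefficients of the required form, again with bounded denominators. \qed

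\end{document}
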